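\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\def\bA{\mathbb{A}}
\def\bD{\mathbb{D}}
\def\bF{\mathbb{F}}
\def\bO{\mathbb{O}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\fg{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fv{\mathfrak{v}}
\def\fX{\mathfrak{X}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

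\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Non-vanishing of Hecke eigenspaces in completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every characteristic zero point of the big Hecke algebra has a nonzero eigenspace in completed cohomology, for definite unitary groups split at $p$ and, at non-Eisenstein decomposed generic maximal ideals, for $\GL_n$ over CM fields containing an imaginary quadratic field in which $p$ splits. This follows from a Nakayama lemma for families of $p$-adic Banach representations of inner forms of $\GL_n$ with locally bounded infinitesimal characters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
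\tableofcontents

\section{Introduction}

\subsection{} Let $p$ be a prime and $L$ a finite extension of $\bQ_p$, with ring of integers $\cO$, uniformizer $\varpi$, and residue field $k$. The {\it completed cohomology} groups $\widetilde H^i$ of a reductive group over $\bQ$, of a fixed tame level and with coefficients in $L$, are admissible Banach representations of its group of $\bQ_p$-points. They carry a commuting action of a profinite $\cO$-algebra $\bT$, the {\it big Hecke algebra}; see \cite{CE, Em2, GN}. A {\it point} $x$ of $\bT$ is a continuous homomorphism from $\bT$ to a finite extension of $L$. We write $\fp_x$ for its kernel.

The points of $\bT$ are the $p$-adic limits of systems of Hecke eigenvalues at finite level, torsion classes included. The representations that the $p$-adic Langlands program attaches to $x$ are the eigenspaces $\widetilde H^i[\fp_x]$. It is a basic problem to show that they are not all zero. Faithfulness of the action does not suffice, because completed homology is in general not finitely generated over $\bT$.

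\subsection{} Two methods are known. If the group at $p$ is $\GL_2(\bQ_p)$, one can use the $p$-adic local Langlands correspondence, see Emerton \cite{Em1}, Pan \cite{Pan}, and Pa\v{s}k\=unas--Tung \cite{PT}. Under Taylor--Wiles hypotheses, Gee and Newton \cite{GN} deduce faithful flatness over $\bT$ from an upper bound on a Gelfand--Kirillov dimension modulo $p$. For $\GL_2$ over unramified fields and generic residual representations, the bound is proved in \cite{BHHMS, HW}. In characteristic zero, general bounds are given in \cite{DPS2}, and Sorgdrager \cite{So} obtained the sharp one for $\GL_2$ and its inner forms over any $p$-adic field, $p>2$; see also \cite{So2}. For $\GL_n$ over a CM field, the second method requires in addition conjectures such as the vanishing of cohomology outside the expected range of degrees. As far as we know, the problem was open in every rank $n\ge3$.

\subsection{}\label{subSet} We solve the problem in the following two settings, for all $n$ and all $p$. In both, $L$ is sufficiently large and $\fm$ is a maximal ideal of $\bT$.
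\begin{itemize}
\item[(U)] The group is a definite unitary group of rank $n$ over a totally real field, split at the places above $p$, with Hecke algebra as in \cite[Section 8]{PQ}. The ideal $\fm$ is arbitrary.
\item[(GL)] The group is $\GL_n$ over a CM field containing an imaginary quadratic field in which $p$ splits, with Hecke algebra as in \cite{IM}. The ideal $\fm$ is non-Eisenstein and decomposed generic.
\end{itemize}

\begin{theorem}\label{thmA} In the settings (U) and (GL), let $x$ be a point of $\bT_\fm$. Then:

(i) For each $i$, the eigenspace $\widetilde H^i_\fm[\fp_x]$ is nonzero if and only if $\fp_x$ contains the annihilator of $\widetilde H^i_\fm$.

(ii) There exists $i$ with $\widetilde H^i_\fm[\fp_x]\ne0$.
\end{theorem}

\subsection{}\label{subLoc} The reason is local. Let $B$ be a finite dimensional semisimple $\bQ_p$-algebra, so that $B^\times$ is a product of inner forms of general linear groups over $p$-adic fields. Let $K\subset B^\times$ be a compact open subgroup, $\fg$ its Lie algebra over $\bQ_p$, and $Z(\fg)$ the center of $U(\fg)$.

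Let $(R,\fm)$ be a complete noetherian local $\cO$-algebra with residue field $k$, and let $\fX$ be its rigid generic fiber. The points $x\in\fX$ are the maximal ideals of $R[1/p]$, and $\fp_x\subset R$ denotes the corresponding prime. For a finitely generated $R[[K]]$-module $M$, put
$$\Pi_x=\Hom^{\rm cont}_\cO(M/\fp_xM,L).$$
This is an admissible Banach representation of $K$, with locally $\bQ_p$-analytic vectors $\Pi_x^{\rm la}$.

\begin{defn}\label{defB} We say that $M$ has {\it locally bounded infinitesimal characters} if for every $z\in Z(\fg)$ and every affinoid $U\subset\fX$ there is a constant $c_{z,U}$ with the following property: for each $x\in U$, the operator $z$ on $\Pi_x^{\rm la}$ is killed by a nonzero polynomial over $L$ whose roots have absolute value at most $c_{z,U}$.
\end{defn}

This holds if $Z(\fg)$ acts on each $\Pi_x^{\rm la}$ by the specialization of one homomorphism $Z(\fg)\to\cO(\fX)$. Below, $\dim$ is the Gelfand--Kirillov dimension, recalled in \ref{subCh}.

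\begin{theorem}\label{thmB} Let $M$ be a finitely generated $R[[K]]$-module with locally bounded infinitesimal characters. Then:

(i) $\Pi_x\ne0$ if and only if $\fp_x\supset\Ann_R(M)$.

(ii) For every $j\ge0$, the set $\{x\in\fX\mid\dim\Pi_x\ge j\}$ is the zero locus of an ideal of $R$.

(iii) If $R$ is a domain of characteristic zero and $M$ is torsion-free over $R$, then $\dim\Pi_x=\dim M/\fm M$ for every $x\in\fX$.
\end{theorem}

No Cohen--Macaulay property is assumed, and the $\Pi_x$ may have any dimension. This is why Theorem \ref{thmA} needs no patching and holds degree by degree. Its global input is the existence of infinitesimal characters, due to Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS1}, Pa\v{s}k\=unas--Quast \cite{PQ}, and Ivan\v{c}i\'c--McDonald \cite{IM}.

The boundedness cannot be dropped. Let $K\simeq\bZ_p$ and $M=\cO[[K]]=\cO[[b]]$, and let $R=\cO[[t]]$ act by $t\mapsto pb$. The action is faithful, but $\Pi_x\neq0$ only if $|t(x)|<|p|$. The infinitesimal characters $\log(1+t(x)/p)$ are unbounded on the disc $|t|\le|p|$.

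\subsection{} The proof confines a relative characteristic variety to the product of the base with a variety of small dimension. For modules over $\mathscr D_X[s_1,\ldots,s_r]$ this technique is due to Maisonobe \cite{Ma}, and Budur, van der Veer, Wu, and Zhou \cite{BVWZ} used it to prove a Nakayama lemma for Cohen--Macaulay modules.

Our characteristic varieties live in characteristic $p$. As in \cite{So}, we obtain their equations from symbols of central elements. We bound their dimension by a variant of the isotropy of the global nilpotent cone \cite{La, Gi}. Gabber's involutivity theorem is not available here. Instead we find a Weyl algebra in a completion of a distribution algebra, and this turns the family into a coherent sheaf with a relative connection. Compare the Bernstein inequalities in \cite{AW} and \cite[Appendix A]{Bo}. Our construction of the Weyl algebra is special to type $A$, and we make no claim for other groups.

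\subsection{} Section \ref{secNil} contains the geometry in characteristic $p$. Theorems \ref{thmB} and \ref{thmA} are proved in Section \ref{secFam}. The standard facts that we use are listed in Section \ref{secApp}.

\section{Nilpotent characteristic varieties}\label{secNil}

\subsection{Notation}\label{subNot} Let $\kappa$ be an algebraic closure of $k$, and $v$ the valuation with $v(p)=1$. Write $B$ as a product of algebras $M_{n_0}(D)$ with $D$ a division algebra. Extend $v$ to $B$ by taking the minimum over all matrix entries, and put $B^\circ=\{v\ge0\}$. Fix an integer $E\ge2$ with $v(B\setminus0)\subset\frac1E\bZ$.

Let $\cB=\bigoplus_\gamma\cB_\gamma$ be the associated graded $\bF_p$-algebra, and $\eps\in\cB_1$ the symbol of $p$. Let $\Tr:\cB\to\bF_p$ be zero in nonzero degrees, and on $\cB_0=\prod M_{n_0}(k_D)$ let it be the sum of the maps $\tr_{k_D/\bF_p}\circ\tr$. The form $\Tr(yy')$ is symmetric and pairs $\cB_\gamma$ perfectly with $\cB_{-\gamma}$.

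Choose a $\bZ_p$-basis $e_1,\ldots,e_r$ of $B^\circ$ whose symbols $\bar e_i$ form a basis of $\bigoplus_{0\le\gamma<1}\cB_\gamma$. Put
$$\gamma_i=v(e_i),\qquad w_i=E\,(1+(p-1)\gamma_i)\in\bZ\cap[E,pE).$$
Let $\bA=\Spec k[X_1,\ldots,X_r]$, with $X_i$ of weight $w_i$. A subset of $\bA$ is {\it conic} if it is stable under the resulting action of $\mathbb G_m$.

The algebra $\cB\otimes_{\bF_p}\kappa$ is a product of algebras $\cB^\sigma$, one for each factor $M_{n_0}(D)$ and each embedding into $\kappa$ of the residue field of its center. Let $d$ be the index of $D$, let $n=n_0d$, and let $q=q_\sigma$ be the ramification index of the center over $\bQ_p$. The presentation of $D$ as a cyclic algebra gives
\begin{equation}\label{eqLoop}
\cB^\sigma=\Delta\, M_n(\kappa[\eta^{\pm1}])\,\Delta^{-1}\subset M_n(\kappa[\zeta^{\pm1}]),\qquad\eta=\zeta^d,
\end{equation}
where $\Delta$ is block diagonal with scalar blocks $1,\zeta,\ldots,\zeta^{d-1}$ of size $n_0$. Here $\zeta$ has degree $-1/dq$, and $\eps=c_\sigma\eta^{-q}$ with $c_\sigma\in\kappa^\times$. We write $\phi^\sigma(\zeta)$ for the components of an element $\phi\in\cB\otimes\kappa$.

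\subsection{Characteristic varieties}\label{subCh} Theorem \ref{thmB} is not affected by shrinking $K$. So from now on $K=1+p^{a_0}B^\circ$ with $a_0\ge2pE$. Put
$$\omega\Big(1+p^{a_0}\sum c_ie_i\Big)=\min_i\,(w_i+v(c_i)).$$
Since $E\le w_i<pE$, this is a $p$-valuation on $K$, and $\omega([g,g'])>\omega(g)+\omega(g')$ for $g,g'\ne1$. The elements $g_i=\exp(p^{a_0}e_i)$ form an ordered basis. Put $b_i=g_i-1$.

Let $S$ be a flat $\cO$-algebra topologically of finite type, and $\bar S=S/\varpi$. The ring $S[[K]]$ consists of all series $\sum c_\beta b^\beta$ with $c_\beta\in S$. Extend $v$ to $S$ using the $\varpi$-adic filtration. For $0<s\le1$ the function
$$v_s\Big(\sum c_\beta b^\beta\Big)=\min_\beta\,(v(c_\beta)+s\,w\cdot\beta)$$
defines a ring filtration, and $v_s(g-1)\ge s\,\omega(g)$; see \cite[Section 4]{ST}. Hence $v_s([b_i,b_j])>s(w_i+w_j)$. It follows that $\bar S[[K]]$, filtered by the weight $w\cdot\beta$, is complete with graded ring $\bar S[X_1,\ldots,X_r]$.

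Let $N$ be a finitely generated $S[[K]]$-module. Its {\it relative characteristic variety} is the support in $\Spec\bar S\times\bA$ of $\gr(N/\varpi N)$, for any good filtration. We denote by
$$\Ch(N)\subset\bA$$
the image of this support. It is conic and constructible, and it is empty only if $N=0$. If $N'$ is a submodule of $N$, then \ref{subFil} and the Artin--Rees lemma for $\varpi$ give
\begin{equation}\label{eqAdd}
\Ch(N)=\Ch(N')\cup\Ch(N/N').
\end{equation}
In particular, if $N$ is $\varpi$-torsion-free, then $\Ch(N)$ depends only on $N[1/p]$.

If $S$ acts through a finite $\cO$-algebra, then $\Ch(N)$ is closed and can be computed over $\cO[[K]]$. The {\it Gelfand--Kirillov dimension} of a finitely generated $k[[K]]$-module is the dimension of its characteristic variety. That of an admissible Banach representation is $\dim\Ch(N)$, for a finitely generated $\cO[[K]]$-lattice $N$ in its dual.

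\subsection{Nilpotent subsets} Identify $\bA(\kappa)$ with $\bigoplus_{0\le\gamma<1}\cB_{-\gamma}\otimes\kappa$ by $X_i(\xi)=\Tr(\bar e_i\xi)$. Let $\Fr$ be the automorphism of the ring $\cB\otimes\kappa$ induced by the $p$-th power map of $\kappa$. For $\xi\in\bA(\kappa)$ with component $\xi_0$ in degree zero, put
$$\phi_\xi=\xi+\eps^{-1}\Fr(\xi_0)\in\cB\otimes\kappa.$$
Our choice of weights gives, for $\mu\in\kappa^\times$,
\begin{equation}\label{eqScale}
\phi^\sigma_{\mu\cdot\xi}(\zeta)=\mu^E\,\phi^\sigma_\xi\big(\mu^{E(p-1)/dq}\,\zeta\big).
\end{equation}

\begin{defn} A constructible subset of $\bA$ or of $\bA_\kappa$ is {\it nilpotent} if $\phi_\xi$ is nilpotent for each of its $\kappa$-points $\xi$.
\end{defn}

Let $C\subset\bA_\kappa$ be closed, irreducible, and nilpotent. Let $\bO_\sigma\subset M_n(\kappa)$ be the conjugacy class of $\phi^\sigma_\xi(\zeta_0)$ for general $(\xi,\zeta_0)\in C\times\kappa^\times$, and put
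$$\delta(C)=\frac12\sum_\sigma q_\sigma\dim\bO_\sigma.$$
We will show that $\dim C\le\delta(C)$.

For any nilpotent class $\bO\subset M_n(\kappa)$ the orbit maps $\GL_n\to\bO$ are smooth. The formula $\theta_y([a,y])=\tr(ay)$ defines a $1$-form $\theta$ on $\bO$, because $ay$ is nilpotent when $a$ commutes with $y$. Up to sign, $d\theta$ is the form $\tr(y[a,a'])$, so it is nondegenerate in every characteristic.

\begin{lemma}\label{lemFlag} Let $Z$ be a smooth variety, $y:Z\to\bO$ a morphism, and $\cF$ a family of complete flags on $Z$ preserved by $y$. View $y$ as a cotangent vector to the flag variety at $\cF$. Then $y^*\theta=\langle y,d\cF\rangle$.
\end{lemma}
\begin{proof} We may pass to a smooth cover of $Z$ and to a dense open subset. So we can assume that $y=gy_0g^{-1}$ with $g:Z\to\GL_n$ and $y_0$ a constant strictly upper triangular matrix, and that $\cF'=g^{-1}\cF$ stays in one Schubert cell. Then $\langle y,d\cF\rangle=\tr(y\,dg\,g^{-1})+\langle y_0,d\cF'\rangle$. The first term is $y^*\theta$. The second is zero, since the tangent vectors to a Schubert cell are induced by upper triangular matrices.
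\end{proof}

\begin{prop}\label{propDim} If $C\subset\bA_\kappa$ is closed, irreducible, and nilpotent, then $\dim C\le\delta(C)$.
\end{prop}
\begin{proof} The group $H=(\cB_0\otimes\kappa)^\times$ is a product of general linear groups. Let $Z$ be the closure of the image of
\begin{equation}\label{eqSat}
H\times C\to\bigoplus_{0\le\gamma\le1}\cB_{-\gamma}\otimes\kappa,\qquad(g,\xi)\mapsto g\phi_\xi g^{-1}.
\end{equation}
For $\phi\in Z$, each $\phi^\sigma$ is a nilpotent matrix polynomial in $\zeta$ of degree at most $dq$. Its extreme coefficients are nilpotent too. For general $\phi$, the component $\phi_0$ lies in a fixed nilpotent $H$-orbit $\bO_0$, and $\eps\phi_{-1}$ lies in $\bO_\infty=\Fr(\bO_0)$.

For each $\sigma$ choose general points $\zeta_1,\ldots,\zeta_q\in\kappa^\times$. Consider the linear map sending $\phi$ to $\phi_0$, $\eps\phi_{-1}$, and all the values $\phi^\sigma(\zeta_i)$. It is injective. Indeed, by \eqref{eqLoop}, an entry of a diagonal block is a polynomial in $\eta$ of degree at most $q$, and any other entry is a power of $\zeta$ times a polynomial in $\eta$ of degree less than $q$. So a small enough smooth dense affine open $Z'\subset Z$ is a locally closed subvariety of
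\begin{equation}\label{eqProd}
\bO_0\times\bO_\infty\times\prod_\sigma\bO_\sigma^{\,q_\sigma}.
\end{equation}

Fix $\sigma$. Choose a complete flag over the field $\kappa(Z)(\eta)$ preserved by $\Delta^{-1}\phi^\sigma\Delta$, and translate it by $\Delta$. Since the flag variety is proper, after shrinking $Z'$ we obtain a family of flags $\cF$ on $Z'\times\bP^1_\zeta$ preserved by $\phi^\sigma$. Then $\Theta=\langle\phi^\sigma,d_{Z'}\cF\rangle$ is a polynomial in $\zeta$ of degree at most $dq$ whose coefficients are $1$-forms on $Z'$. Conjugation by $\Delta$ does not change $\Theta$, so $\Theta$ is a polynomial in $\eta$ of degree at most $q$. The constant term, the coefficient of $\eta^q$, and the values at $\zeta_1^d,\ldots,\zeta_q^d$ of such a polynomial satisfy a fixed linear relation with no zero coefficient. By Lemma \ref{lemFlag}, these $q+2$ forms are, up to nonzero constants, the pullbacks of the forms $\theta$ on the corresponding factors of \eqref{eqProd}. Differentiate the relations and add them over $\sigma$. We find that $Z'$ is isotropic for a symplectic form on \eqref{eqProd}. Thus
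$$\dim Z\le\dim\bO_0+\delta(C).$$

Finally, suppose that $(g,\xi')$ maps to $\phi_\xi$ under \eqref{eqSat}. Then $\xi'$ is determined by $g$. Comparing degrees $0$ and $-1$ shows that $g\Fr(g)^{-1}$ centralizes $\Fr(\xi_0)$. The map $g\mapsto g\Fr(g)^{-1}$ has finite fibers, so the general fiber of \eqref{eqSat} has dimension at most $\dim H-\dim\bO_0$. Hence $\dim Z\ge\dim C+\dim\bO_0$.
\end{proof}

\subsection{Specialization at $\eps=1$}\label{subSpec} The $\bF_p$-algebra $\bar\fl=\cB/(\eps-1)$ has basis $\bar e_1,\ldots,\bar e_r$, and
$$\bar\fl\otimes\kappa\simeq\prod_\sigma M_n\big(\kappa[\eta]/(\eta^q-c_\sigma)\big).$$
We identify $\bar\fl$ with its dual using the trace $\overline{\Tr}(y)=\sum_{j\in\bZ}\Tr(\eps^jy)$. For $\nu\ge0$, let $\psi_\nu(\xi)$ be the image of $\Fr^\nu(\phi_\xi)$ in $\bar\fl\otimes\kappa$. This defines a finite morphism $\psi_\nu:\bA\to\Spec\Sym(\bar\fl\otimes k)$, given by
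\begin{equation}\label{eqPsi}
\psi_\nu^*(\bar e_i)=\begin{cases}X_i^{p^\nu}+X_i^{p^{\nu+1}}&\text{if }\gamma_i=0,\\ X_i^{p^\nu}&\text{if }\gamma_i>0.\end{cases}
\end{equation}
An element of a product of matrix algebras over commutative local rings has {\it constant type} if each component is conjugate to a nilpotent Jordan matrix. By the Skolem--Noether theorem, ring automorphisms preserve this property.

\begin{lemma}\label{lemGood}
(1) If $Y\subset\bA$ is conic and constructible, and $\psi_\nu(Y(\kappa))$ consists of nilpotent elements for some $\nu$, then $Y$ is nilpotent.

(2) Let $C\subset\bA_\kappa$ be closed, irreducible, conic, and nilpotent. There is a dense open $C^\circ\subset C$ such that, for each $\nu$, the set $\psi_\nu(C^\circ)$ lies in a single conjugacy class of $\bar\fl\otimes\kappa$. This class has constant type and dimension $2\delta(C)$.
\end{lemma}
\begin{proof} Since $\Fr$ is a ring automorphism, we can take $\nu=0$. In (1), formula \eqref{eqScale} shows that $\phi_\xi^\sigma(\zeta_0)$ is nilpotent for all $\zeta_0\in\kappa^\times$, so $\phi_\xi$ is nilpotent.

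In (2), let $C^\circ$ be the set of $\xi$ such that $\phi_\xi^\sigma(\zeta_0)\in\bO_\sigma$ for all $\sigma$ and all roots $\zeta_0$ of $\zeta^{dq}=c_\sigma$. It is open, and it is nonempty by \eqref{eqScale}. For $\xi\in C^\circ$, the matrix $\Delta^{-1}\phi_\xi^\sigma\Delta$ maps a neighborhood of the roots of $\eta^q=c_\sigma$ to $\bO_\sigma$. Since $\GL_n\to\bO_\sigma$ is smooth, its reduction modulo $\eta^q-c_\sigma$ is conjugate to the Jordan matrix of $\bO_\sigma$. The class of that matrix over $\kappa[\eta]/(\eta^q-c_\sigma)$ has dimension $q\dim\bO_\sigma$.
\end{proof}

\section{Families of Iwasawa modules}\label{secFam}

We first prove a Nakayama lemma over closed polydiscs, Proposition \ref{propAff}. It gives closed analytic subsets of an open polydisc, which we then show to be algebraic.

Until \ref{subPB} we take $R=\cO[[t_1,\ldots,t_m]]$, so that $\fX$ is the open unit polydisc. For $a\ge1$ put
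$$S_a=\cO\langle t_1,\ldots,t_m,u_1,\ldots,u_m\rangle/(\varpi u_1-t_1^a,\ldots,\varpi u_m-t_m^a).$$
It is flat over $\cO$, its reduction is Gorenstein, and its generic fiber is the closed polydisc $\fX_a=\{|t_i|^a\le|\varpi|\}$. The letter $S$ denotes one of the rings $S_a$. If $N$ is a module over $R[[K]]$ or $S[[K]]$ and $x$ is a point of the generic fiber, we write $N(x)$ for the largest $\varpi$-torsion-free quotient of $N/\fp_xN$. We write $V(\fp)$ for the zero locus of an ideal $\fp$ in the generic fiber.

\subsection{}\label{subD} Fix $\lambda$ with $\lambda^E=p$, and a sufficiently large finite extension $L_1$ of $L(\lambda)$, with integers $\cO_1$ and residue field $k_1$. The lattice
$$\fl=\bigoplus_i\cO_1\,\lambda^{-E\gamma_i}e_i\subset B\otimes_{\bQ_p}L_1$$
is the unit ball of the tensor product norm. Hence it is a subring, with reduction $\bar\fl\otimes k_1$. Lifting matrix units, we write $\fl$ as a product of algebras $M_n(\cE)$ with $\cE$ local, finite, and free over $\cO_1$. The symbols of central elements of $B$ span the center of $\cB$, so the center of $\fl$ surjects onto that of its reduction. Therefore each $\cE$ is commutative. On each factor, $\overline\Tr$ lifts to $\chi\circ\tr$ for an $\cO_1$-linear form $\chi$ on $\cE$, and the pairing $\chi(\tr(yy'))$ is perfect.

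For $\nu\ge1$ choose $\tau$ with $\tau^{p^\nu(p-1)}=\lambda$, and put
$$s=v(\tau),\qquad h=p^{a_0+\nu}\,\tau^{-p^\nu E}.$$
As $\nu\to\infty$ we have $s\to0$ and $|h|\to0$. Let $L'$ be a finite extension of $L_1(\tau)$, which we enlarge when needed, with $\cO',\varpi',k'$ as usual. Put $X_i=\tau^{-w_i}b_i$ and
$$\cD_S=\Big\{\sum c_\beta X^\beta\ \Big|\ c_\beta\in S\otimes_\cO\cO',\ c_\beta\to0\Big\}.$$
We use this notation for any $S$ as in \ref{subCh}, and we write $\cD=\cD_\cO$. By \ref{subCh}, $\cD_S$ is a $\varpi'$-adically complete ring with commutative reduction $(\bar S\otimes k')[X]$, so it is noetherian. The map $S[[K]]\to\cD_S[1/p]$ is flat, by \ref{subFil} applied to the filtrations $v_s$. The ring $\cD[1/p]$ is the completion of the distribution algebra $D(K,L')$ for $v_s$. In particular it contains $U(\fg)$.

\begin{lemma}\label{lemLie} We have $h\fl\subset\cD$. The map $\bar\fl\to k'[X]$ induced by $y\mapsto hy$ is $\psi_\nu^*$.
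\end{lemma}
\begin{proof} We have $p^{a_0}e_i=\log(1+\tau^{w_i}X_i)$, and $p^\nu sw_i=\frac1{p-1}+\gamma_i$. The coefficient of $X_i^{p^{\nu+j}}$ in the logarithm has valuation $p^j(\frac1{p-1}+\gamma_i)-\nu-j$. For $\gamma_i>0$ this is minimal only at $j=0$, and for $\gamma_i=0$ exactly at $j=0,1$. The exponents that are not powers of $p$ give larger valuations. Now compare with \eqref{eqPsi}.
\end{proof}

For $S=\cO$, the next lemma is a form of results in \cite[Section 8]{ST} and \cite{So}.

\begin{lemma}\label{lemLat} Let $N$ be a finitely generated $\varpi$-torsion-free $S[[K]]$-module. For $\nu\gg0$, the module $\cD_S[1/p]\otimes_{S[[K]]}N$ has a finitely generated $\cD_S$-lattice $N^\circ$ with
$$N^\circ/\varpi'N^\circ\simeq\gr(N/\varpi N)\otimes_kk'.$$
\end{lemma}
\begin{proof} Choose three terms of a resolution of $N/\varpi N$ by finite filtered free modules whose associated graded complex is exact. Since $N$ has no $\varpi$-torsion, they lift to an exact sequence $F_2\to F_1\to F_0\to N\to0$ with $F_i$ free over $S[[K]]$.

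Extend scalars to $\cD_S[1/p]$, and multiply each basis vector of filtration degree $j$ by $\tau^{-j}$. A matrix entry $\sum c_\beta b^\beta$ from degree $j$ to degree $j'$ is then multiplied by $\tau^{j'-j}$, and $c_\beta\in\varpi S$ whenever $w\cdot\beta<j-j'$. Suppose that $s(j-j')<v(\varpi)$ for the finitely many pairs that occur. Then we get a complex $F_2^\circ\to F_1^\circ\to F_0^\circ$ of free $\cD_S$-modules whose reduction is the associated graded complex tensored with $k'$. The reduction is exact in the middle, so $N^\circ={\rm coker}(F_1^\circ\to F_0^\circ)$ has no $\varpi'$-torsion.
\end{proof}

\begin{prop}\label{propNil} Let $N$ be a finitely generated $\varpi$-torsion-free $S[[K]]$-module. Suppose that for every $z\in Z(\fg)$ there is a constant $c_z$ such that, for all $x$, the action of $z$ on $D(K,L)\otimes_{\cO[[K]]}N(x)$ is killed by a nonzero polynomial with roots of absolute value at most $c_z$. Then $\Ch(N)$ is nilpotent.
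\end{prop}
\begin{proof} The hypothesis extends by linearity to $z\in Z(\fg)\otimes L_1$. Identify $\fl$ with its dual. On each factor $M_n(\cE)$, take the non-leading coefficients of the characteristic polynomial and expand them in a basis of $\cE$. This gives finitely many invariant homogeneous elements $f\in\Sym(\fl)$ of positive degree. The common zeros of their reductions $\bar f$ are nilpotent. By Lemma \ref{lemGood} (1), it suffices to show that each $\psi_\nu^*\bar f$ vanishes on $\Ch(N)$ for $\nu\gg0$.

Let $j=\deg f$, and let $z\in Z(\fg)\otimes L_1$ be the symmetrization of $f$. It does not depend on $\nu$. By Lemma \ref{lemLie}, for $\nu\gg0$ the central element $h^jz$ lies in $\cD$ and reduces to $\psi_\nu^*\bar f$. Take $\nu$ so large that also $N^\circ$ exists and $|h|^{-j}>c_z$.

Suppose that $\psi_\nu^*\bar f$ does not vanish on $\Ch(N)$. Let $S^+=S\langle u_0\rangle$ and consider the $\cD_{S^+}$-module
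$$N^+=N^\circ\langle u_0\rangle/(u_0h^jz-1).$$
Its reduction is the localization of $N^\circ/\varpi'$ at $\psi_\nu^*\bar f$, which is nonzero. It has no $\varpi'$-torsion, since $u_0h^jz-1$ is injective on $(N^\circ/\varpi')[u_0]$. So $N^+[1/p]$ has a simple quotient $Q$.

By Theorem \ref{thmAW}, the affinoid algebra $S^+[1/p]$ acts on $Q$ through one of its residue fields. Thus $Q$ is killed by some $\fp_x$, and $u_0$ acts by an algebraic number of absolute value at most $1$. Hence $z$ is killed on $Q$ by a polynomial whose roots have absolute value at least $|h|^{-j}$. But the image of $N^\circ[1/p]$ in $Q$ is a nonzero quotient of $\cD[1/p]\otimes_{\cO[[K]]}N(x)$. This contradicts $|h|^{-j}>c_z$.
\end{proof}

\subsection{} We call elements $P_i,y_i$ of an $\cO'$-algebra {\it Weyl pairs} if $[P_i,y_i]=h$ and all other commutators among them vanish. We construct such pairs by the induction along mirabolic subalgebras that goes back to Gelfand and Kirillov \cite{GK}. From here on we extend scalars in $\fl$ to $\cO'$.

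\begin{lemma}\label{lemWeyl} Let $W$ be a local $\cO'$-algebra with residue field $k'$. Let $\iota:M_n(\cE)\to W$ be $\cO'$-linear, with $[\iota(y),\iota(y')]=h\,\iota([y,y'])$. Suppose that $\iota(y)$ and $\chi(\tr(yJ))$ have the same image in $k'$ for all $y$, where $J$ is a nilpotent Jordan matrix with class $\bO\subset M_n(\kappa)$. Then $W$ contains $\frac12\rk\cE\cdot\dim\bO$ Weyl pairs. They commute with every element that commutes with the image of $\iota$.
\end{lemma}
\begin{proof} Arrange that the ones of $J$ are below the diagonal and that the block sizes increase. Let $\fq_j\subset M_j(\cE)\subset M_n(\cE)$ consist of the $j\times j$ matrices with last row zero. Then $\fq_j=M_{j-1}(\cE)\ltimes\fv$, where $\fv=\cE^{j-1}$ is the last column.

Suppose that $\iota$ is given on $\fq_j$ and that $J_{j,j-1}=1$. Use $\chi$ to identify $\Spec\Sym(\fv)$ with the $\cO'$-scheme of rows of length $j-1$ over $\cE$. The reduction of $\iota|_\fv$ is the point $\rho=(0,\ldots,0,1)$. Let $\Omega$ be the principal open subset of rows with invertible last entry. Since $W$ is local, $\iota|_\fv$ extends to a ring homomorphism $\iota:\cO(\Omega)\to W$.

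The orbit map of $\rho$ under $\GL_{j-1}(\cE)$ has a section over $\Omega$ sending $\rho$ to $1$: replace the last row of the identity matrix by the given row. The stabilizer of $\rho$ has Lie algebra $\fq_{j-1}$. The section therefore gives an isomorphism of Lie algebroids
$$\cO(\Omega)\otimes_{\cO'}M_{j-1}(\cE)\simeq{\rm Der}_{\cO'}\cO(\Omega)\ltimes\big(\cO(\Omega)\otimes_{\cO'}\fq_{j-1}\big).$$
Map the left side to $W$ by $f\otimes y\mapsto\iota(f)\iota(y)$. Commutators of the images, with each other and with $\iota(\cO(\Omega))$, are $h$ times the images of the corresponding brackets. So the linear coordinates on $\Omega$ and the dual vector fields give $(j-1)\rk\cE$ Weyl pairs. The elements $1\otimes\fq_{j-1}$ on the right give a new map $\iota':\fq_{j-1}\to W$ whose image commutes with these pairs. Since the section sends $\rho$ to $1$, the maps $\iota'$ and $\iota$ have the same reduction on $\fq_{j-1}$.

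Let $l$ be the size of the last block of $J$. Apply this step for $j=n,\ldots,n-l+2$, and then restrict to $M_{n-l}(\cE)\subset\fq_{n-l+1}$. Removing a largest block from $J$ lowers $\frac12\dim\bO$ by $\sum_{i=1}^{l-1}(n-i)$. So the lemma follows by induction on $n$.
\end{proof}

For $\xi\in\bA(k')$, let $\fn\subset\cD$ be the maximal ideal of $\xi$. Let $\widehat\cD$ and $\widehat\cD_S$ be the $\fn$-adic completions of $\cD$ and $\cD_S$. This completion is exact on finitely generated modules, by \ref{subAR}.

\begin{lemma}\label{lemCoord} Let $C$ and $C^\circ$ be as in Lemma \ref{lemGood} (2). Let $\xi\in C^\circ$ and $\delta=\delta(C)$. For $L'$ large enough, the maximal ideal of $\widehat\cD$ contains Weyl pairs $P_i,y_i$, $1\le i\le\delta$, such that $y_1,\ldots,y_\delta$ generate an ideal of finite colength in the complete local ring of $C$ at $\xi$.
\end{lemma}
\begin{proof} The reduction of the enveloping algebra of the Lie lattice $h\fl$ is $\Sym(\bar\fl\otimes k')$. Let $W$ be the completion of this enveloping algebra at the point $\psi_\nu(\xi)$. By Lemma \ref{lemLie} there is a local homomorphism $W\to\widehat\cD$ that reduces to $\psi_\nu^*$. The point $\psi_\nu(\xi)$ has constant type. So Lemma \ref{lemWeyl}, applied to each factor of $\fl$, gives $\delta$ Weyl pairs in $W$. After subtracting constants they lie in the maximal ideal.

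The ring $W$ has no $\varpi'$-torsion, and $h^{-1}[\ ,\ ]$ induces the Lie--Poisson bracket on $W/\varpi'$. Hamiltonian vector fields are tangent to the conjugacy class of $\psi_\nu(\xi)$. Hence the differentials of the $P_i$ and $y_i$ are independent on its tangent space. The class is smooth of dimension $2\delta$, so these functions are formal coordinates on it. Since $\psi_\nu$ is finite, the complete local ring of $C$ at $\xi$ is finite over $k'[[P,y]]$.

By Proposition \ref{propDim}, its support over $k'[[P,y]]$ has dimension at most $\delta$. The projectivized tangent cone of the support has dimension at most $\delta-1$ in $\bP^{2\delta-1}$. The symplectic group acts transitively on $\bP^{2\delta-1}$, so a general Lagrangian subspace meets the tangent cone only at $0$. Enlarge $L'$, and make a linear symplectic change of the pairs over $\cO'$ after which this subspace is $\{y=0\}$.
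\end{proof}

\subsection{} Let $N$ be a finitely generated module over $S[[K]]$ or $R[[K]]$. For $C\subset\bA$ closed and irreducible, put
$$\Sigma_C(N)=\{x\mid C\subset\Ch(N(x))\}.$$
The next proposition is the central step of the proof.

\begin{prop}\label{propAff} Let $Y\subset\bA$ be closed, conic, and nilpotent, and let $C$ be an irreducible component of $Y$. Let $S=S_a$, and let $N$ be a finitely generated $\varpi$-torsion-free $S[[K]]$-module with $\Ch(N)\subset Y$. Then:
\begin{itemize}
\item[(1)] $\Sigma_C(N)$ is Zariski closed in the affinoid $\fX_a$;
\item[(2)] $\Sigma_C(N)$ is nonempty if $C\subset\Ch(N)$;
\item[(3)] an element of $S$ that is injective on $N$ does not vanish identically on any irreducible component of $\Sigma_C(N)$.
\end{itemize}
\end{prop}
\begin{proof} Choose a component $C_1$ of $C_\kappa$, and a point $\xi\in C_1^\circ$ lying on no other component of $Y_\kappa$. Put $\delta=\delta(C_1)$. For each $\nu$ take $P_i,y_i$ as in Lemma \ref{lemCoord}. The functor
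$$\Phi=\widehat\cD_S[1/p]\otimes_{S[[K]]}(\ \cdot\ )$$
is exact on finitely generated modules. Its values are modules over the commutative rings
$$A_0=\cO[[y_1,\ldots,y_\delta]][1/p]\ \subset\ A=S[[y_1,\ldots,y_\delta]][1/p],$$
and $[P_i,g]=h\,\partial g/\partial y_i$ for $g\in A$. In the first three steps, $N'$ is a $\varpi$-torsion-free subquotient of $N$, and $\nu$ is so large that Lemma \ref{lemLat} applies to $N'$.

\smallskip
{\it Step 1: $\Phi(N')$ is finitely generated over $A$, and it is nonzero if and only if $\xi\in\Ch(N')$.} The $\fn$-adic completion $\widehat N'$ of $N'^\circ$ has no $\varpi'$-torsion, and $\Phi(N')=\widehat N'[1/p]$. The reduction of $\widehat N'$ is the completion of $\gr(N'/\varpi N')\otimes k'$ along $\Spec\bar S\times\{\xi\}$. This gives the second claim. By \eqref{eqAdd}, a power of the ideal of $Y$ kills this reduction. So $\widehat N'/(\varpi',y)\widehat N'$ is finite over $\bar S$, by Lemma \ref{lemCoord}. As $\widehat N'$ is $(\varpi,y)$-adically separated, it is finite over $S[[y]]$.

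\smallskip
{\it Step 2: fibers.} For every $x$, the module $\Phi(N'(x))=\Phi(N')/\fp_x\Phi(N')$ is finite over $A_0$. Its annihilator in $A_0$ is stable under all $\partial/\partial y_i$. If this ideal has a zero in the open polydisc, then all its elements have zero Taylor series there. Hence $\Phi(N'(x))$ is either zero or faithful over $A_0$.

Now fix $x$, and suppose that Lemma \ref{lemLat} also applies to $N'(x)$. Then
\begin{equation}\label{eqFib}
\Phi(N'(x))\ne0\iff C\subset\Ch(N'(x)).
\end{equation}
The implication from right to left is Step 1. Conversely, if $\Phi(N'(x))\neq0$, then its lattice from Step 1 is finite and faithful over $\cO[[y]]$, so the reduction of the lattice has dimension $\delta$. Thus $\Ch(N'(x))$ has dimension $\delta\ge\dim C$ at $\xi$. Near $\xi$ it lies in $C$, so it contains $C$.

\smallskip
{\it Step 3: if $N'$ is a torsion-free module over a domain $S/\fp$ and $\xi\in\Ch(N')$, then $\Phi(N'(x))\ne0$ for all $x\in V(\fp)$.} Let $\Sigma'$ be the support of the finite $S[1/p]$-module $\Phi(N')/(y)\Phi(N')$. It is Zariski closed. By the first part of Step 2, it is the set of $x$ with $\Phi(N'(x))\ne0$. So every maximal ideal of $A$ in the support of $\Phi(N')$ lies over a point of $\Sigma'$. The ring $A$ is Jacobson, see \ref{subRig}. Hence any $g\in S$ vanishing on $\Sigma'$ acts nilpotently on $\Phi(N')\ne0$. Since $\Phi$ is exact, $g$ is not injective on $N'$, and so $g\in\fp$. Thus $V(\fp)\subset\Sigma'$.

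\smallskip
{\it Step 4: conclusion.} By \ref{subPrime}, $N$ has a finite filtration whose graded pieces $N_i$ are torsion-free modules over domains $S/\fp_i$, with $\varpi\notin\fp_i$. For $\nu\gg0$, the support of $\Phi(N)$ over $A$ is the union of the supports of the $\Phi(N_i)$. By Steps 1 and 3, $\Phi(N(x))\ne0$ exactly when $x$ belongs to
$$\Sigma=\bigcup_{i\,:\ \xi\in\Ch(N_i)}V(\fp_i).$$
This set does not depend on $\nu$. Applying \eqref{eqFib} to each $x$ separately, we get $\Sigma=\Sigma_C(N)$. This proves (1), and (2) follows from \eqref{eqAdd}.

Let $\fp$ be the prime ideal of an irreducible component of $\Sigma$. The localization $\Phi(N)_\fp$ is nonzero and is killed by a power of $\fp$. So no element of $\fp$ is injective on $\Phi(N)$, and hence none is injective on $N$. This proves (3).
\end{proof}

\subsection{} To pass from $R$ to $S_a$ we use strict transforms. For large $a$ they retain the whole special fiber.

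\begin{lemma}\label{lemStrict} Let $M$ be a finitely generated $\varpi$-torsion-free $R[[K]]$-module. For each $a$ there is a finitely generated $\varpi$-torsion-free $S_a[[K]]$-module $M_a$ such that:
\begin{itemize}
\item[(1)] $M_a(x)[1/p]=M(x)[1/p]$ for all $x\in\fX_a$;
\item[(2)] an element of $R$ that is injective on $M$ is injective on $M_a$;
\item[(3)] $\Ch(M_a)\subset\Ch(M/\fm M)$, with equality for $a\gg0$.
\end{itemize}
\end{lemma}
\begin{proof} Let $u_i$ act on $M[1/p]$ as $t_i^a/\varpi$, and let $M'$ be the $R[[K]][u]$-submodule generated by $M$. Let $M_a$ be the completion of $M'$ for the maximal ideal of $R[[K]]$. The corresponding completion of $R[[K]][u]/(\varpi u_i-t_i^a)$ is $S_a[[K]]$, and completion is exact by \ref{subAR}. This gives (2) and the absence of $\varpi$-torsion. The module $M'\otimes_{R[u]}S_a/\fp_x$ is finite over $\cO[[K]]$, so it is already complete. This gives (1).

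The ideal $\fm$ is nilpotent in $S_a/\varpi$, and $M_a/\fm M_a$ is a quotient of $k[u][[K]]\otimes_{k[[K]]}M/\fm M$. This gives the inclusion in (3).

For the equality it suffices to show that $M/\fm M$ is a quotient of $M'/(u)M'$, that is, that $M\cap(u)M'\subset\fm M$. By the Artin--Rees lemma there is $j_0$ such that $\varpi M\cap\fm^{j+j_0}M\subset\varpi\fm^jM$ for all $j\ge0$. Let $a>j_0$. An element $e\in M\cap(u)M'$ can be written as
$$e=\sum_{j=1}^l\varpi^{-j}z_j,\qquad z_j\in\fm^{aj}M.$$
Then $z_l\in\varpi M$, and so $\varpi^{-1}z_l\in\fm^{a(l-1)+1}M$. If $l>1$ we absorb this element into $z_{l-1}$ and repeat. If $l=1$ we obtain $e\in\fm M$.
\end{proof}

\begin{lemma}\label{lemPar} Let $M$ be a finitely generated $\varpi$-torsion-free $R[[K]]$-module, and let $C$ be an irreducible component of $Y=\Ch(M/\fm M)$. There are $f_1,\ldots,f_c\in\fm$ and $l\ge1$ such that:
\begin{itemize}
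\item[(1)] $|t_i(x)|^l\le\max(|\varpi|,|f_1(x)|,\ldots,|f_c(x)|)$ for all $i$ and all $x\in\Sigma_C(M)$;
\item[(2)] for every $\alpha\in(\varpi\cO)^c$, the largest $\varpi$-torsion-free quotient $M^\alpha$ of $M/(f-\alpha)M$ satisfies $C\subset\Ch(M^\alpha/\fm M^\alpha)$.
\end{itemize}
\end{lemma}
\begin{proof} Consider the finitely generated $\cO[[K]]$-modules that are killed by a power of $\varpi$ and have characteristic variety in $Y$. The multiplicity along $C$ is an additive function $\ell$ on them. For a quotient $Q$ of $M$ put $\ell_Q(j)=\ell(Q/\fm^jQ)$. Choose $f_1,\ldots,f_c\in\fm$, with $c$ minimal, such that $\ell_{Q_0}$ is bounded for $Q_0=M/(\varpi,f)M$. Choose $l$ with $\ell(\fm^lQ_0/\fm^{l+1}Q_0)=0$.

Let $x\in\Sigma_C(M)$, let $\cO_x$ be the ring of integers of its residue field, and put $N=\cO_x\cdot M(x)\subset M(x)[1/p]$. Then $\ell(N/\varpi N)>0$. Let $I=\fm\cO_x$ and $J=(\varpi,f)\cO_x$. The module $(I^l+J)N/(I^{l+1}+J)N$ is a quotient of $\cO_x\otimes_\cO\fm^lQ_0/\fm^{l+1}Q_0$, so it has multiplicity zero. Since $N$ is flat over $\cO_x$, this forces $I^l+J=I^{l+1}+J$. Hence $I^l\subset J$, which is (1).

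For (2), suppose first that $g\in\fm$ is injective on a quotient $Q$ of $M$. The Artin--Rees lemma gives $j_0$ with $\ell_{Q/gQ}(j)\le\ell_Q(j)-\ell_Q(j-j_0)$ for large $j$. Summing from $j+1$ to $2j$, we get
\begin{equation}\label{eqHS}
j\,\ell_{Q/gQ}(j)\le j_0\,\ell_Q(2j).
\end{equation}
Next, let $Q$ be any quotient with $\ell_Q(j)=O(j^i)$, $i\ge1$, and let $T$ be its $\fm$-power torsion submodule. By the Artin--Rees lemma, $T$ embeds in some $Q/\fm^jQ$, so $\ell(T)$ is defined. By \ref{subPrime}, some $g\in\fm$ is injective on $Q/T$. Then $\ell_{Q/gQ}(j)=O(j^{i-1})$ by \eqref{eqHS}.

Now assume that (2) fails for $\alpha$, so that $\ell_{M^\alpha}=0$. Put $Q=M/(f-\alpha)M$. Then $Q/\varpi Q=Q_0$, and $\varpi^iQ\simeq M^\alpha$ for some $i$. Hence $\ell_Q\le i\,\ell_{Q_0}$ is bounded. Filtering $M/\fm^jM$ by the powers of the ideal $(f-\alpha)$, we find $\ell_M(j)=O(j^c)$. By \eqref{eqHS}, $\ell_{M/\varpi M}(j)=O(j^{c-1})$. If $c=0$, this contradicts $\ell(M/\fm M)>0$. If $c\ge1$, the preceding paragraph gives $c-1$ elements of $\fm$ that cut $M/\varpi M$ down to a quotient with bounded $\ell$-function. This contradicts the minimality of $c$.
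\end{proof}

\begin{prop}\label{propMain} Let $\fp\subset R$ be a prime ideal with $\varpi\notin\fp$. Let $M$ be a finitely generated $(R/\fp)[[K]]$-module that is torsion-free over $R/\fp$. If $Y=\Ch(M/\fm M)$ is nilpotent, then $\Ch(M(x))=Y$ for every $x\in V(\fp)$.
\end{prop}
\begin{proof} We have $\Ch(M(x))\subset Y$, because $M(x)/\varpi$ is a quotient of some $M/\fm^jM$. Let $C$ be a component of $Y$ and put $\Sigma=\Sigma_C(M)\subset V(\fp)$. We must show that $\Sigma=V(\fp)$. By Lemma \ref{lemStrict} and Proposition \ref{propAff} (1), $\Sigma$ is a closed analytic subset of $\fX$. Give it the reduced structure.

The elements of Lemma \ref{lemPar} define a map $f:\Sigma\to\bD^c$ to the open unit polydisc. By part (1) of that lemma, the preimage of a closed polydisc is an affinoid contained in a closed polydisc inside $\fX$. So $f$ is proper, and hence finite, by \cite[9.6]{BGR}. For $\alpha\in(\varpi\cO)^c$, apply Lemma \ref{lemStrict} and Proposition \ref{propAff} (2) to $M^\alpha$. By Lemma \ref{lemPar} (2) we obtain a point of $\Sigma_C(M^\alpha)\subset\Sigma\cap f^{-1}(\alpha)$. Thus the image of $f$ is a closed analytic set containing $(\varpi\cO)^c$. It follows that $f$ is surjective and that $\dim\Sigma=c$.

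Let $g\in R$, and consider its characteristic polynomial on $f_*\cO_\Sigma$ over the meromorphic functions on $\bD^c$. Its coefficients are analytic, as $\bD^c$ is normal. They are bounded by $1$, as $g$ is. So they lie in $\cO[[T_1,\ldots,T_c]]$. Substitute $f_i$ for $T_i$ and evaluate the polynomial at $g$. The result is an element of $R$ that vanishes on every $c$-dimensional component of $\Sigma$. By Proposition \ref{propAff} (3) and Lemma \ref{lemStrict} (2), this element is not injective on $M$, so it lies in $\fp$.

Therefore $R/\fp$ is integral over the image of $\cO[[T_1,\ldots,T_c]]$, and $\dim V(\fp)\le c$. The rigid space $V(\fp)$ is irreducible by \ref{subRig}, and it contains the closed analytic subset $\Sigma$ of dimension $c$. Hence $\Sigma=V(\fp)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}.}\label{subPB} We can replace $R$ by a power series ring surjecting onto it. The $\varpi$-power torsion of $M$ is killed by a fixed power of $\varpi$, so we can also assume that it is zero. By Theorem \ref{thmST} and Lemma \ref{lemStrict} (1), each $M_a$ satisfies the hypothesis of Proposition \ref{propNil}. By Lemma \ref{lemStrict} (3), the variety $Y=\Ch(M/\fm M)$ is therefore nilpotent.

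By \ref{subPrime}, $M$ has a finite filtration whose graded pieces $N_i$ are nonzero torsion-free modules over domains $R/\fp_i$, with $\varpi\notin\fp_i$. By the Artin--Rees lemma, $N_i/\fm N_i$ is a subquotient of some $M/\fm^jM$. So $Y_i=\Ch(N_i/\fm N_i)$ is contained in $Y$, and it is nilpotent. It is nonempty, because $\fm$ lies in the Jacobson radical of $R[[K]]$.

Likewise $N_i/\fp_xN_i$ is a subquotient of some $M/\fp_x^jM$. With \eqref{eqAdd}, this shows that $\Ch(M(x))=\bigcup_i\Ch(N_i(x))$. Proposition \ref{propMain} now gives
$$\Ch(M(x))=\bigcup_{i\,:\ x\in V(\fp_i)}Y_i.$$
Since $V(\Ann_RM)=\bigcup_iV(\fp_i)$, parts (i) and (ii) follow. Part (iii) is the case of a filtration with one step. \hfill$\Box$

\subsection{Proof of Theorem \ref{thmA}.} In both settings the group at $p$ is a product of general linear groups over $p$-adic fields. The completed homology $\widetilde H_{i,\fm}$ with coefficients in $\cO$ is finitely generated over $\cO[[K]]$, and $\widetilde H^i_\fm=\Hom_\cO^{\rm cont}(\widetilde H_{i,\fm},L)$, see \cite{CE}. We use two known facts.
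\begin{itemize}
\item[(a)] There is a closed nilpotent ideal $I\subset\bT_\fm$ such that $R=\bT_\fm/I$ is a quotient of the deformation ring of a Galois pseudocharacter. In particular $R$ is noetherian. For (U) one has $I=0$, see \cite[Section 8]{PQ}. For (GL) see \cite{Sc, NT}.
\item[(b)] The Sen polynomials of this pseudocharacter define a homomorphism $Z(\fg)\to\cO(\fX)$, by \cite{DPS1} and \cite[Theorem 1.1]{PQ}. The center $Z(\fg)$ acts on $\widetilde H^i_\fm[\fp_x]^{\rm la}$ through its specialization at $x$, by \cite[Proposition 8.3]{PQ} for (U) and by \cite[Theorem 1.2]{IM} for (GL).
\end{itemize}
Put $M=\widetilde H_{i,\fm}/I\widetilde H_{i,\fm}$. Then $\Pi_x=\widetilde H^i_\fm[\fp_x]$, so $M$ has locally bounded infinitesimal characters. Since $I$ is nilpotent and the $\varpi$-power torsion of $\widetilde H_{i,\fm}$ has bounded exponent, the annihilators of $M$, $\widetilde H_{i,\fm}$, and $\widetilde H^i_\fm$ have the same zeros in $\fX$. Thus (i) follows from Theorem \ref{thmB} (i).

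Suppose that all the eigenspaces of $x$ vanish. By (i), some $t\in\bT_\fm\setminus\fp_x$ kills $\widetilde H_{i,\fm}$ for every $i$. The Hochschild--Serre spectral sequence shows that a fixed power of $t$ kills the homology with coefficients in $\cO/\varpi^j$, for all $j$ and at all small levels. The complexes computing this homology have bounded length, so a larger fixed power of $t$ acts on them as zero in the derived category. By the definition of $\bT$, the element $t$ is nilpotent. This contradicts $t\notin\fp_x$. \hfill$\Box$

\section{Appendix}\label{secApp}

We list here the general results used above. Noetherian means left and right noetherian.

\subsection{}\label{subAR} Let $I$ be a two-sided ideal of a noetherian ring, and let $N'\subset N$ be finitely generated modules. If the Rees ring of $I$ is noetherian, the {\it Artin--Rees lemma} holds: there is $j_0$ such that $N'\cap I^{j+j_0}N\subset I^jN'$ for all $j\ge0$. This applies to ideals generated by central elements. It also applies to the maximal ideal of $R[[K]]$, and to its extension to a polynomial ring over $R[[K]]$, see \cite[Chapter II]{LvO}.

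Suppose instead that $I$ is generated by a sequence in which each element is central modulo the preceding ones. Then the $I$-adic topology of $N$ still induces that of $N'$, by \cite[Theorem 4.2.7]{MR}. In both cases, $I$-adic completion is exact on finitely generated modules and agrees with extension of scalars to the completed ring.

\subsection{}\label{subPrime} Let $N$ be a noetherian module over an algebra over a commutative noetherian ring $S$. An ideal $\fp\subset S$ that is maximal among the annihilators of nonzero elements of $N$ is prime, and the submodule $N[\fp]$ is torsion-free over $S/\fp$. So $N$ has a finite filtration whose graded pieces are nonzero torsion-free modules over domains $S/\fp_i$. It follows that the zero divisors on $N$ form a finite union of primes, each the annihilator of a nonzero element. If $N$ has no $\varpi$-torsion, then neither has $N/N[\fp]$, so one can take $\varpi\notin\fp_i$ for all $i$.

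\subsection{}\label{subFil} A complete filtered ring with noetherian graded ring is noetherian. A module with a good filtration has a resolution by finite filtered free modules whose associated graded complex is exact. If the graded ring is commutative, the support of $\gr N$ and its generic multiplicities do not depend on the good filtration, and they are additive in short exact sequences. See \cite[Chapters I--III]{LvO}.

A filtered homomorphism between complete filtered rings with noetherian graded rings is flat if the induced map of graded rings is flat, see \cite[Proposition 1.2]{ST}.

\subsection{} We use two theorems on distribution algebras and their completions.

\begin{theorem}\label{thmST} (\cite[Theorem 7.1]{ST}) If $\Pi$ is an admissible Banach representation of $K$ with dual $N[1/p]$, where $N$ is finitely generated over $\cO[[K]]$, then the dual of $\Pi^{\rm la}$ is $D(K,L)\otimes_{\cO[[K]]}N$.
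\end{theorem}

\begin{theorem}\label{thmAW} (\cite[Section 8, Corollary 8.6]{AW}) Let $\mathcal A$ be a flat, $\varpi$-adically complete $\cO$-algebra such that $\mathcal A/\varpi$ is a finitely generated commutative Gorenstein $k$-algebra. Then every endomorphism of a simple $\mathcal A[1/p]$-module is algebraic over $L$.
\end{theorem}

\subsection{}\label{subRig} Let $\mathcal A$ be a quotient of a ring $\cO\langle u_1,\ldots,u_i\rangle[[y_1,\ldots,y_j]]$. Then $\mathcal A[1/p]$ is Jacobson, since $\mathcal A$ is noetherian and $p$ lies in its radical. Its maximal ideals are the points of the rigid generic fiber, and their residue fields are finite over $L$, see \cite[Lemma 7.1.9]{dJ}. If $\mathcal A$ is a domain flat over $\cO$, then its rigid generic fiber is irreducible, see \cite[Theorem 2.3.1]{Co}.

\end{document}
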